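\documentclass[11pt]{article}
\usepackage{latexsym}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{lemma}{Lemma}

\def\qed{\ \hfill$\Box$}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}

\title{{\bf Separating the cliques of a graph from its stable sets or
finding an odd hole or antihole}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A CS-separator of a graph is a family of vertex sets such that, for
every clique $K$ and every stable set $S$ disjoint from $K$, some
member contains $K$ and avoids $S$. In 1991 Yannakakis asked whether
perfect graphs have CS-separators of polynomial size. We prove that
they do: every graph on $n$ vertices has an odd hole, an odd antihole,
or a CS-separator of size $\mathcal O(n^{10})$. The main tool holds in
all graphs: there are at most $n^6$ vertex sets such that, for every
partition $(A,B)$ of the vertices, one of them agrees with $B$ outside
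one component of $A$ and one anticomponent of $B$.
\end{abstract}

\section{Introduction}

A \emph{hole} is a chordless cycle on at least four vertices, and an
\emph{antihole} is the complement of a hole. A graph is \emph{Berge}
if it has no odd hole and no odd antihole as an induced subgraph.
Perfect graphs are clearly Berge, and the converse is the Strong
Perfect Graph Theorem \cite{CRST}. A \emph{CS-pair} of a graph $G$ is
a pair $(K,S)$ where $K$ is a clique, $S$ is a stable set and
$K\cap S=\emptyset$. A vertex set $X$ \emph{separates} $(K,S)$ if
$K\subseteq X$ and $S\cap X=\emptyset$. A \emph{CS-separator} is a
family of vertex sets such that each CS-pair is separated by one of
them.

Yannakakis \cite{Yan} met these objects while studying linear programs
for the stable set polytope of a perfect graph. He proved the
following:
\begin{quote}
{\it Any graph on $n$ vertices has a CS-separator of size
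$n^{\mathcal O(\log n)}$.}
\end{quote}
He asked whether polynomial size is enough, for all graphs or at least
for perfect graphs; see also Lov\'asz \cite{Lov}. For all graphs the
answer is no. This was shown by G\"o\"os \cite{Goos}, whose lower bound
was improved in \cite{BBGJK}, and Pabbaraju \cite{Pab} recently
obtained the optimal bound $n^{\Omega(\log n)}$.

For perfect graphs the question has stayed open, and as far as we know
no published bound improves on the general one. The answer was known to
be positive for several subclasses. Yannakakis \cite{Yan} treated
comparability graphs and chordal graphs. Bousquet, Lagoutte and
Thomass\'e \cite{BLT} treated the graphs that exclude a fixed split
graph, and the hereditary classes with the strong Erd\H{o}s-Hajnal
property; weakly chordal graphs have that property \cite{BBT}, but
perfect graphs do not \cite{Fox}. Lagoutte and Trunck \cite{LT} treated
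the perfect graphs with no balanced skew partition. Bousquet, Lagoutte,
Maffray and Pastor \cite{BLMP} treated cap-free graphs, which include
Meyniel graphs.

We answer the question for all perfect graphs. Our main theorem is:
\begin{quote}
{\it For any graph $G$ on $n\ge 2$ vertices, either $G$ contains an odd
hole or an odd antihole, or $G$ has a CS-separator of size at most
$4n^{10}$ (or both).}
\end{quote}

Cameron and Edmonds \cite{CE} proposed that theorems about perfect
graphs be proved by polytime algorithms which accept any graph, and
return either the desired object or an obstruction to perfection, each
easy to check. Cameron, Edmonds, L\'ev\^eque and Maffray \cite{CELM}
did this for colorings and strong stable sets of Meyniel graphs. Our
proof is such an algorithm once the pairs to be separated are listed.
It gives the following statement, from which the main theorem follows
by listing all CS-pairs.
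\begin{quote}
{\it For any graph $G$ on $n\ge 2$ vertices and any list of $p$
CS-pairs of $G$, one can find, in time polynomial in $n$ and $p$,
either an odd hole or an odd antihole, or at most $4n^{10}$ sets such
that each pair of the list is separated by one of them.}
\end{quote}

The proof is self-contained and uses no decomposition theorem. In
Section~\ref{approx} we show that, in any graph, $n^6$ sets describe
all partitions $(A,B)$ of the vertices, up to errors that lie in one
component of $A$ and one anticomponent of $B$. In Section~\ref{cut} we
extend a CS-pair of a Berge graph to a partition in which any such
errors can be repaired with four vertices, unless the pair can be
separated directly. The two steps are combined in Section~\ref{sep}.
Section~\ref{strong} gives a consequence for strong stable sets.

Throughout, $G$ has vertex set $V$, with $|V|=n\ge 2$, and
$\overline G$ is its complement. For $X\subseteq V$, we write $N(X)$
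for the set of vertices outside $X$ that have a neighbor in $X$, and we
put $N[X]=X\cup N(X)$ and $M(X)=V\setminus N[X]$. Braces are omitted
when $X$ is a single vertex. The \emph{components} of $X$ are the
vertex sets of the components of $G[X]$, and its \emph{anticomponents}
are those of $\overline G[X]$. Two sets are \emph{nested} if one
contains the other.

%%%%%%
\section{Approximating the cuts of a graph}
\label{approx}

In this section $G$ is an arbitrary graph. A \emph{cut} is an ordered
partition $c=(A,B)$ of $V$ into two \emph{sides}, which may be empty.
The \emph{parts} of $c$ are the components of $A$ and the
anticomponents of $B$; we call them the components and the
anticomponents of $c$. The cut $c$ \emph{splits} a pair of vertices if
they lie on the same side and in different parts. Thus a pair split by
$c$ is either a non-edge inside $A$ or an edge inside $B$.

A set $F\subseteq V$ \emph{approximates} $c$ if the symmetric
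difference $F\triangle B$ contains no pair split by $c$. Equivalently,
$A\cap F$ meets at most one component of $A$, and $B\setminus F$ meets
at most one anticomponent of $B$. The goal of this section is:

\begin{lemma}\label{lem:approx}
For any family $\C$ of cuts of $G$, there is a family $\F$ of at most
$n^6$ sets such that each cut of $\C$ is approximated by a member of
$\F$. Such a family can be found in time polynomial in $n$ and $|\C|$.
\end{lemma}

We begin by comparing two cuts $c=(A,B)$ and $c'=(A',B')$. Say that
$c'$ approximates $c$ if the set $B'$ does. The two cuts are
\emph{unrelated} if neither approximates the other. Every cut
approximates itself.

\begin{lemma}\label{lem:two}
If $c$ and $c'$ are unrelated, then each of them splits some pair
contained in $B\triangle B'$. The pairs contained in $B\triangle B'$
that are split by $c$ or by $c'$ are either all edges or all non-edges.
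\end{lemma}

{\it Proof.} The first assertion is the definition of unrelated cuts.
Suppose that $c$ splits a non-edge and $c'$ splits an edge, both
contained in $B\triangle B'$. Then both pairs lie in $A\cap B'$. The
first shows that $G[A\cap B']$ is disconnected, and the second shows
that its complement is disconnected, which is impossible. The same
holds with $c$ and $c'$ exchanged. So, inside $B\triangle B'$, every
pair split by $c$ is of the same kind as every pair split by $c'$, and
the second assertion follows from the first. \qed

\medskip

Therefore, when $c$ and $c'$ are unrelated, exactly one of the
following holds.
\begin{itemize}
\item[(a)] (The pairs are edges.) The set $A\cap B'$ contains an edge
split by $c'$, and is contained in a single component $P$ of $c$.
Moreover, $c'$ splits no non-edge inside $B$.
\item[(b)] (The pairs are non-edges.) The set $B\cap A'$ contains a
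non-edge split by $c'$, and is contained in a single anticomponent $P$
of $c$. Moreover, $c'$ splits no edge inside $A$.
\end{itemize}
In either case we say that $c'$ \emph{points to} the part $P$ of $c$.
Exchanging $c$ and $c'$ does not change which case holds.

Now fix a family $\C$ of cuts and let $c\in\C$. A component of $c$ is
\emph{marked} if it contains an edge split by some member of $\C$. An
anticomponent of $c$ is \emph{marked} if it contains a non-edge split
by some member of $\C$. In particular, any part to which a member of
$\C$ points is marked. The cut $c$ is \emph{branching} if it has at
least two marked components or at least two marked anticomponents.
These notions depend on $\C$, and the following algorithm computes them
anew at each call.

\begin{quote}
{\sc Algorithm Candidates}

{\it Input:} A non-empty family $\C$ of cuts.

{\it Output:} A list of subsets of $V$.

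{\it Initialization:} Let $\C_1$ be the set of branching cuts of $\C$,
and let $\C_0=\C\setminus\C_1$. For each vertex $x$, let $\mathcal A_x$
be the set of cuts of $\C_0$ in which $x$ lies in an unmarked
component, and let $\mathcal B_x$ be the set of cuts of $\C_0$ in which
$x$ lies in an unmarked anticomponent.

{\it General step:}\\
1. For each $x$, discard the cuts in the smaller of $\mathcal A_x$ and
$\mathcal B_x$, breaking ties arbitrarily. Output the union $F$ of the
unmarked anticomponents of the cuts of $\C_0$ that were not
discarded.\\
2. If $\C_1$ is empty, return. Otherwise choose a cut $c\in\C_1$ that
is approximated by the fewest members of $\C_1$.\\
3. For each part $P$ of $c$, let $\C_P$ be the set of cuts of $\C_1$
that are unrelated to $c$ and point to $P$. Call the algorithm on each
non-empty $\C_P$.
\end{quote}

We analyze the recursion by counting small vertex sets that cannot be
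inherited by two branches. This is a familiar way to bound a
decomposition tree, used for CS-separators in \cite{BLMP}. A
\emph{quad} of $\C$ is a set of four vertices that induces a hole or an
antihole (that is, $C_4$ or $2K_2$), and each of whose six pairs is
split by some member of $\C$. Let $q(\C)$ be the number of quads of
$\C$. A quad of a subfamily of $\C$ is also a quad of $\C$.

\begin{lemma}\label{lem:count}
Suppose that each cut of $\C$, and each set output by {\sc Candidates}
on input $\C$, approximates at most $m$ members of $\C$. Then
\[
|\C|\le (2n+1)\,m\,(4q(\C)+1).
\]
\end{lemma}

\emph{Proof of Lemma~\ref{lem:count}.} We use induction on $|\C|$, with
the notation of the algorithm. We start with the cuts that do not
branch.
\begin{quote}
(1) $|\C_0|\le (2n+1)m$.
\end{quote}
Let $x$ be a vertex, and take $c'=(A',B')$ in $\mathcal A_x$ and
$c''=(A'',B'')$ in $\mathcal B_x$, so that $x\in A'\cap B''$. Suppose
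that these cuts are unrelated. In case (a), $x$ lies in the component
of $c'$ to which $c''$ points. In case (b), $x$ lies in the
anticomponent of $c''$ to which $c'$ points. In either case that part
is marked, a contradiction. So one of $c',c''$ approximates the other.
It follows that
\[
|\mathcal A_x|\,|\mathcal B_x|\le m\,(|\mathcal A_x|+|\mathcal B_x|),
\]
and so the smaller of the two families has at most $2m$ members. Hence
Step~1 discards at most $2nm$ cuts.

Let $(A',B')\in\C_0$ be a cut that is not discarded. The set $F$
contains its unmarked anticomponents. If $x$ lies in one of its
unmarked components, then $\mathcal A_x$ was not the family chosen at
$x$, so all of $\mathcal B_x$ was discarded, and $x\notin F$. Thus
$F\triangle B'$ is contained in the marked parts of this cut. As the
cut is not branching, $F$ approximates it. So at most $m$ cuts of
$\C_0$ are not discarded. This proves (1).

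If $\C_1$ is empty we are done, so let $c=(A,B)$ be the cut chosen in
Step~2. By averaging, at most $m$ members of $\C_1$ approximate $c$.
Also, $c$ approximates at most $m$ of them. Every other member of
$\C_1$ belongs to some $\C_P$, so
\[
|\C_1|\le 2m+\sum_P|\C_P|,
\]
where it suffices to sum over the marked parts $P$ of $c$. Suppose that
$c$ has $a$ marked components and $b$ marked anticomponents, and put
$h=\binom a2+\binom b2$.
\begin{quote}
(2) $\sum_P q(\C_P)\le q(\C)-h$.
\end{quote}
Let $Q$ be a quad of $\C_P$. First suppose that $P$ is a component. By
(a), no non-edge of $Q$ lies inside $B$, so $Q\cap B$ is a clique.
Deleting a clique from $C_4$ or from $2K_2$ always leaves an edge. So
$Q$ has an edge inside $A$. Any such edge is split by some
$(A',B')\in\C_P$, and therefore lies in $A\cap B'\subseteq P$. When $P$
is an anticomponent we argue in the same way in $\overline G$, using
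(b). In summary:
\begin{itemize}
\item if $P$ is a component, then $Q$ has no non-edge inside $B$, it
has an edge inside $A$, and all its edges inside $A$ lie in $P$;
\item if $P$ is an anticomponent, then $Q$ has no edge inside $A$, it
has a non-edge inside $B$, and all its non-edges inside $B$ lie in $P$.
\end{itemize}
So $Q$ determines $P$, and no two of the families $\C_P$ share a quad.

Now take two marked components of $c$, and in each of them an edge
split by a member of $\C$. These edges induce a $2K_2$, whose four
non-edges are split by $c$. This is a quad of $\C$, and by the summary
above it is not a quad of any $\C_P$. Likewise, two marked
anticomponents give a $C_4$ that is a quad of $\C$ and of no $\C_P$. We
obtain $h$ distinct quads in this way. This proves (2).

Since $c$ is branching, $h\ge 1$. Also $h\ge (a-1)+(b-1)$, and so
$a+b+1\le h+3\le 4h$. Each non-empty $\C_P$ satisfies the hypothesis of
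the lemma with the same $m$, and is smaller than $\C$ because it does
not contain $c$. By induction, (1) and (2),
\begin{align*}
|\C| &\le (2n+1)m+2m+(2n+1)m\,\big(4(q(\C)-h)+a+b\big)\\
     &\le (2n+1)m\,\big(4q(\C)+1+(a+b+1-4h)\big)\\
     &\le (2n+1)m\,(4q(\C)+1),
\end{align*}
as required. \qed

\medskip

\emph{Proof of Lemma~\ref{lem:approx}.} For $n\ge2$ we have
$(2n+1)\big(4\binom n4+1\big)\le n^5$. Let $\C$ be non-empty, and
consider the sets output by {\sc Candidates} together with the sides
$B$ of the cuts $(A,B)\in\C$. By Lemma~\ref{lem:count}, one of them
approximates at least $|\C|/n^5$ members of $\C$. Put this set in $\F$,
delete the cuts that it approximates, and repeat while some cut
remains. There are at most $2^n$ cuts at the start, and
\[
2^n(1-n^{-5})^{n^6}\le 2^ne^{-n}<1.
\]
So there are at most $n^6$ rounds.

The families $\C_P$ are pairwise disjoint and do not contain $c$, so
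one round makes at most $|\C|$ calls to {\sc Candidates}. Apart from
its recursive calls, each call clearly takes time polynomial in $n$ and
$|\C|$. \qed

%%%%%%
\section{Extending a CS-pair to a cut}
\label{cut}

We need two preliminary lemmas. The first is a standard observation,
and it is the only place where odd holes occur in the proof. The second
is a special case of a theorem of Sands, Sauer and Woodrow \cite{SSW};
we include a proof for completeness.

\begin{lemma}\label{lem:nested}
Suppose that $G$ has no odd hole.
\begin{itemize}
\item[(i)] Let $v$ be a vertex, let $R\subseteq N(v)$ be a stable set,
and let $x,y\in M(v)$ be adjacent. Then $N(x)\cap R$ and $N(y)\cap R$
are nested.
\item[(ii)] Let $Z$ induce a connected subgraph, let $L\subseteq M(Z)$
be a clique, and let $x,y\in N(Z)$ be non-adjacent. Then $N(x)\cap L$
and $N(y)\cap L$ are nested or disjoint.
\end{itemize}
\end{lemma}

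\begin{lemma}\label{lem:ssw}
Let $\le_1$ and $\le_2$ be reflexive and transitive relations on a
finite non-empty set $E$, such that any two elements are comparable in
at least one of them. Then there is $e_0\in E$ such that every $e\in E$
satisfies $e_0\le_1 e$ or $e_0\le_2 e$.
\end{lemma}

\emph{Proof of Lemma~\ref{lem:nested}.} If (i) fails, take $s\in R$
adjacent to $x$ and not to $y$, and $s'\in R$ adjacent to $y$ and not
to $x$. Then $v$-$s$-$x$-$y$-$s'$-$v$ is a hole of length five. If (ii)
fails, take $k\in L$ adjacent to $x$ and not to $y$, $k'\in L$ adjacent
to $y$ and not to $x$, and $k''\in L$ adjacent to both. Let $P$ be a
chordless path from $x$ to $y$ with interior in $Z$. Then
$P\cup\{k''\}$ and $P\cup\{k,k'\}$ induce holes whose lengths differ by
one, and one of them is odd. \qed

\medskip

\emph{Proof of Lemma~\ref{lem:ssw}.} Write $x\le y$ when $x\le_1y$ or
$x\le_2y$. Take a counterexample with $|E|$ minimum; then $|E|\ge2$.
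For each $x\in E$ there is $f(x)\in E\setminus\{x\}$ such that
$f(x)\le y$ for all $y\ne x$. Since $E$ is a counterexample,
$f(x)\not\le x$. So $f(x)$ determines $x$, and $f$ is a permutation.
Moreover, for each $x$ we can choose $i(x)\in\{1,2\}$ with
$x\le_{i(x)}f(x)$. Consider a cycle of $f$. If $i$ is constant on it,
then transitivity gives $f(x)\le x$ for $x$ on the cycle, which is
false. So there are $x$, $y=f(x)$ and $z=f(y)$ with $x\le_1y$ and
$y\le_2z$. As $x\ne y$, we have $z\le x$. If $z\le_1x$ then $z\le_1y$,
and if $z\le_2x$ then $y\le_2x$. Both are impossible. \qed

\medskip

We now define a small family of sets that depends only on $G$. Fix a
linear order on $V$.

\begin{quote}
{\sc Algorithm Grow}

{\it Input:} A set $U\subseteq V$, a vertex $r$ and an integer $t\ge0$.

{\it Output:} A set $Z=Z(U,r,t)$, which is empty or induces a connected
subgraph.

{\it Initialization:} Let $Z=\emptyset$ if $t=0$, and $Z=\{r\}$
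otherwise.

{\it General step:} While $|Z|<t$ and $U\cap N(Z)\ne\emptyset$, add to
$Z$ the least vertex of $U\cap N(Z)$.
\end{quote}

Call a set \emph{simple} in $G$ if it has the form $N[u]$, or the form
$N(u)\cup N(v)$, or the form
\begin{equation}\label{eq:simple}\tag{$*$}
\big(N[Z]\cap N[u_1]\cap N[u_2]\big)\ \cup\
\big(N[v_1]\cap N[v_2]\big)\ \cup\ N(v_3)\ \cup\ N(v_4),
\end{equation}
where $Z=Z(M(\{u_1,u_2,u_3,u_4\}),r,t)$ and $0\le t<n$. The vertices
named here need not be distinct. A set of the form (\ref{eq:simple}) is
determined by nine vertices and the integer $t$. So there are at most
$n^{10}+n^2+n$ simple sets.

For the rest of this section we assume that $G$ has no odd hole, and we
fix a CS-pair $(K,S)$, with $K$ and $S$ non-empty, that \emph{no simple
set separates}. Call a vertex $v$
\begin{itemize}
\item \emph{low} if some vertex of $K\cap M(v)$ has no neighbor in
$S\cap N(v)$;
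\item \emph{high} if some vertex of $S\cap N(v)$ is adjacent to all of
$K\cap M(v)$.
\end{itemize}
Replacing $G$ by $\overline G$ and $(K,S)$ by $(S,K)$ exchanges these
two definitions. Let $A$ be the set of low vertices and $B$ the set of
high vertices.

\begin{lemma}\label{lem:cut}
$(A,B)$ is a cut, with $S\subseteq A$ and $K\subseteq B$.
\end{lemma}

\begin{lemma}\label{lem:comp}
For every component $C$ of $A$, there are $k,k'\in K$, possibly equal,
that have no common neighbor in $S\cap C$.
\end{lemma}

\emph{Proof of Lemma~\ref{lem:cut}.} Let $v$ be a vertex, and put
$K_v=K\cap M(v)$ and $S_v=S\cap N(v)$. Clearly $v$ cannot be both low
and high. If $K_v$ and $S_v$ are both empty, then $(K,S)$ is separated
by $N[v]$ when $v\notin S$, and by $N(v)$ when $v\in S$. These sets are
simple, so this does not happen. If $S_v$ is empty, as it is when
$v\in S$, then $v$ is low. If $K_v$ is empty, as it is when $v\in K$,
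then $v$ is high. Suppose that neither is empty. By
Lemma~\ref{lem:nested}(i), the sets $N(k)\cap S_v$ with $k\in K_v$ form
a chain. If the smallest of them is empty then $v$ is low. Otherwise
any of its vertices shows that $v$ is high. \qed

\medskip

\emph{Proof of Lemma~\ref{lem:comp}.} As in the path argument of
Gy\'arf\'as \cite{Gya}, we grow a connected set and stop just before
its neighborhood becomes too large. Say that a subset of $K$ is
\emph{covered} if it is contained in $N(s)\cup N(s')$ for some
$s,s'\in S$. The empty set is covered. The set $K$ is not, since
otherwise the simple set $N(s)\cup N(s')$ would separate $(K,S)$.

Pick $r\in C$, and put $Z_i=Z(A,r,i)$ for $0\le i\le |C|$. These sets
increase from $\emptyset$ to $C$, one vertex at a time. Let $t$ be the
largest index such that $K\cap M(Z_t)$ is not covered. Put $Z=Z_t$ and
$L=K\cap M(Z)$.
\begin{quote}
(1) There are $k,k'\in L$ with no common neighbor in $S\cap N[Z]$.
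\end{quote}
No vertex of $L$ has a neighbor in $Z$. Pick $k\in L$. If $k$ has no
neighbor in $S\cap N(Z)$, take $k'=k$. Otherwise consider the sets
$N(s)\cap L$, where $s$ ranges over the neighbors of $k$ in
$S\cap N(Z)$. They all contain $k$, so they form a chain by
Lemma~\ref{lem:nested}(ii). Since $L$ is not covered, some $k'\in L$
lies outside the largest of them. This proves (1).

The definition of $Z$ involves $A$, and hence the whole of $K$ and $S$.
We show that four vertices are enough to replace $A$.
\begin{quote}
(2) There are vertices $u_3,u_4$ such that
$Z=Z(M(\{k,k',u_3,u_4\}),r,t)$.
\end{quote}
Let $E$ be the set of high vertices of $N(Z)$ that are adjacent to
neither $k$ nor $k'$. We first find $u_3,u_4\in M(Z)$ such that
$E\subseteq N(u_3)\cup N(u_4)$. If $E$ is empty, take $u_3=u_4=k$.
Suppose that it is not. Note that $k,k'\notin E$, as $k,k'\in M(Z)$.
Put $R=S\cap N(k)\cap N(k')$. By (1), we have $R\subseteq M(Z)$.

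Each $e\in E$ is high, so it has a neighbor $s_e\in S$ that is adjacent
to all of $K\cap M(e)$. Since $s_e$ is also adjacent to $e$, it is
adjacent to all of $K\setminus N(e)$. In particular $s_e\in R$, and so
$N(e)\cap R$ is non-empty. For any $e,e'\in E$, possibly equal, some
vertex of $L$ is adjacent to neither $s_e$ nor $s_{e'}$, because $L$ is
not covered. That vertex is adjacent to both $e$ and $e'$. So the sets
$N(e)\cap L$ are non-empty and intersect pairwise.

Let $e,e'\in E$ be distinct. If they are non-adjacent, then
$N(e)\cap L$ and $N(e')\cap L$ are nested, by
Lemma~\ref{lem:nested}(ii). If they are adjacent, then $N(e)\cap R$ and
$N(e')\cap R$ are nested, by Lemma~\ref{lem:nested}(i) with $v=k$. Thus
Lemma~\ref{lem:ssw} gives $e_0\in E$ such that every $e\in E$ satisfies
\[
N(e_0)\cap L\subseteq N(e)\qquad\mbox{or}\qquad
N(e_0)\cap R\subseteq N(e).
\]
Take $u_3\in N(e_0)\cap L$ and $u_4\in N(e_0)\cap R$. Both lie in
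$M(Z)$, and $E\subseteq N(u_3)\cup N(u_4)$, as desired.

Put $U=M(\{k,k',u_3,u_4\})$. These four vertices lie in $M(Z)$, so
$Z\subseteq U$. Every high vertex of $N(Z)$ is adjacent to one of them,
and $Z\subseteq A$, so $U\cap N[Z]\subseteq A$. Now let $1\le i<t$. The
set $U\cap N(Z_i)$ is contained in $A\cap N(Z_i)$. It contains the
least vertex of $A\cap N(Z_i)$, because that vertex belongs to
$Z_{i+1}\subseteq Z$. So, until it has $t$ vertices, Algorithm
{\sc Grow} makes the same choices in $U$ as in $A$. This proves (2).

If $Z=C$, the lemma follows from (1). Suppose that $Z\ne C$. Then
$t<n$, and $Z_{t+1}=Z\cup\{z\}$ for some low vertex $z$. Choose
$k_z\in K\cap M(z)$ with no neighbor in $S\cap N(z)$. By the maximality
of $t$, there are $s,s'\in S$ such that
$K\cap M(Z_{t+1})\subseteq N(s)\cup N(s')$. By (2), the set
\[
X=\big(N[Z]\cap N[k]\cap N[k']\big)\ \cup\
\big(N[z]\cap N[k_z]\big)\ \cup\ N(s)\ \cup\ N(s')
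\]
is simple. Each vertex of $K$ lies in $N[Z]$, in $N[z]$ or in
$M(Z_{t+1})$, and $K$ is a clique, so $K\subseteq X$. The first term of
$X$ avoids $S$ by (1), the second by the choice of $k_z$, and the last
two because $S$ is stable. So a simple set separates $(K,S)$, a
contradiction. \qed

%%%%%%
\section{Finding a separator}
\label{sep}

We can now prove the statements of the introduction. Let $G$ be Berge,
and let a list of CS-pairs of $G$ be given. A set $X$ separates $(S,K)$
in $\overline G$ if and only if $V\setminus X$ separates $(K,S)$ in
$G$. Let $\mathcal X_1$ consist of $\emptyset$, $V$, the simple sets of
$G$, and the complements of the simple sets of $\overline G$.

Consider a pair $(K,S)$ of the list that no member of $\mathcal X_1$
separates. Then $K$ and $S$ are non-empty, and the results of
Section~\ref{cut} apply both to $(K,S)$ in $G$ and to $(S,K)$ in
$\overline G$. Lemma~\ref{lem:cut} associates a cut $(A,B)$ with
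$(K,S)$, and the cut associated with $(S,K)$ in $\overline G$ is
$(B,A)$. Let $\C$ be the family of all the cuts $(A,B)$ that arise from
such pairs, and let $\F$ be the family given by Lemma~\ref{lem:approx}.
Let $\mathcal X_2$ consist of the sets
\[
\big(F\cap N[u_1]\cap N[u_2]\big)\ \cup\ N(v_1)\ \cup\ N(v_2),
\qquad F\in\F,\quad u_1,u_2,v_1,v_2\in V.
\]

\begin{lemma}\label{lem:final}
Each pair of the list is separated by a member of
$\mathcal X_1\cup\mathcal X_2$, and
$|\mathcal X_1\cup\mathcal X_2|\le 4n^{10}$.
\end{lemma}

{\it Proof.} Let $(K,S)$ be a pair of the list that no member of
$\mathcal X_1$ separates. Let $(A,B)$ be its cut, and let $F\in\F$
approximate this cut. There are a component $C$ of $A$ and an
anticomponent $T$ of $B$ such that $A\cap F\subseteq C$ and
$B\setminus F\subseteq T$. By Lemma~\ref{lem:comp}, some $k,k'\in K$
have no common neighbor in $S\cap C$. By the same lemma in
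$\overline G$, there are $s,s'\in S$ with
$K\cap T\subseteq N(s)\cup N(s')$. Put
\[
X=\big(F\cap N[k]\cap N[k']\big)\ \cup\ N(s)\ \cup\ N(s').
\]
Since $K\subseteq B$, every vertex of $K$ lies in $F$ or in $T$, and in
both cases it lies in $X$. No vertex of $S$ lies in $N(s)\cup N(s')$.
Since $S\subseteq A$, a vertex of $S\cap F$ lies in $C$, and so it is
not in $N[k]\cap N[k']$. Thus $X\in\mathcal X_2$ separates $(K,S)$.
Finally,
\[
|\mathcal X_1|+|\mathcal X_2|\le 2+2(n^{10}+n^2+n)+n^6\cdot n^4
\le 4n^{10},
\]
because $n\ge2$. \qed

\medskip

When the list contains every CS-pair, Lemma~\ref{lem:final} is the main
theorem.

It remains to run the construction on an arbitrary graph with a list of
$p$ pairs. The family $\mathcal X_1$ is computed in polynomial time.
For each pair that it does not separate, we follow the proofs of
Lemmas~\ref{lem:cut} and~\ref{lem:comp}, in $G$ and in $\overline G$,
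for every vertex and every part. These proofs use the absence of odd
holes only through polynomially many applications of
Lemma~\ref{lem:nested}, each to explicitly computed sets and vertices.
We test the conclusion of each application. If a test fails, the proof
of Lemma~\ref{lem:nested} yields an odd hole of $G$ or of $\overline G$
after at most one shortest path computation. If none fails, the
conclusions of Lemmas~\ref{lem:cut} and~\ref{lem:comp} hold for all
these pairs, which is all that Lemma~\ref{lem:final} needs. Since
$|\C|\le p$, the families $\F$ and $\mathcal X_2$ are then found in
time polynomial in $n$ and $p$.

\medskip

\emph{Remark:} A failed test produces either a hole of length five or
two holes of consecutive lengths. So the bound $4n^{10}$ holds for
every graph $G$ with no hole of length five such that neither $G$ nor
$\overline G$ has two holes of consecutive lengths.

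%%%%%%
\section{Strong stable sets}
\label{strong}

A stable set is \emph{strong} if it meets every maximal clique. As
stressed in \cite{CELM}, this definition does not provide a short
certificate, since there may be exponentially many maximal cliques.
That paper works instead with a sufficient condition which can be
checked in polytime. In a Berge graph, polynomially many conditions
describe the strong stable sets exactly.

\begin{lemma}\label{lem:strong}
Let $G$ be Berge and let $\mathcal K$ be any family of cliques of $G$.
There is a family $\mathcal Y$ of at most $4n^{10}$ vertex sets such
that a stable set meets every member of $\mathcal K$ if and only if it
meets every member of $\mathcal Y$.
\end{lemma}

{\it Proof.} Take a CS-separator of size at most $4n^{10}$, and let
$\mathcal Y$ consist of its members that contain a clique of
$\mathcal K$. A set that meets every member of $\mathcal K$ meets every
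member of $\mathcal Y$. If a stable set $S$ misses some
$K\in\mathcal K$, then a member of the separator that separates $(K,S)$
belongs to $\mathcal Y$ and misses $S$. \qed

\medskip

Taking the maximal cliques for $\mathcal K$, we obtain a description of
the strong stable sets. Taking the maximum cliques of a perfect graph,
we obtain a description of the stable sets that occur as a color class
in some optimal coloring. The family $\mathcal Y$ depends on $G$, and
we do not claim that it can be computed from $G$ in polytime.

%%%%%%
\section{Comments}

Suppose that one player holds a clique of a fixed perfect graph and
another holds a stable set. By the main theorem, their disjointness has
a proof of $10\log_2n+\mathcal O(1)$ bits that each player can check
alone, namely the index of a separating set. This is optimal up to the
constant factor, since in a graph with no edge the $n$ pairs
$(\{v\},V\setminus\{v\})$ need distinct sets. For general graphs
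$\Omega(\log^2n)$ bits are needed \cite{Pab}. We have not tried to
optimize the exponent $10$.

The stable set polytope of a perfect graph is defined by the clique and
non-negativity inequalities. The main theorem shows that the non-zero
entries of its slack matrix can be covered by $4n^{10}+n$ rectangles
that contain no zero entry. So the rectangle covering bound of
\cite{Yan} cannot give a superpolynomial lower bound on the size of
extended formulations of these polytopes. Whether they have extended
formulations of polynomial size is a stronger question of Yannakakis,
which is not settled here.

The algorithm of Section~\ref{sep} is polynomial in the length of its
list, and a graph can have exponentially many CS-pairs. We do not know
whether a CS-separator of a Berge graph can be constructed in time
polynomial in $n$ alone. The simple sets can be, so it would suffice to
construct, in that time, a family that approximates all the cuts of a
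given graph.

\end{document}
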